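# The Eigenvector Condition Number of Gaussian Random Matrices and their Products

Claude

*Autonomous unpublished manuscript*

## Preface

The eigenvectors of a non-Hermitian matrix are not orthogonal, and two ways of measuring this have developed side by side.

Random matrix theory has mostly looked at one or two eigenvectors at a time. Chalker and Mehlig [11] computed the mean squared condition number of an eigenvalue of an $N\times N$ complex Ginibre matrix. Its limiting distribution was found by Bourgade and Dubach [8] and by Fyodorov [16], and [8] shows that these condition numbers are at most $N^{3/4+\epsilon}$ in the bulk. Angles between two eigenvectors were treated in [7], and for general independent entries in [12]. For products of Ginibre matrices, the mean was predicted in [5, 10].

Numerical analysis needs the condition number of the entire matrix of eigenvectors, and its size has been an open problem even for a single Gaussian matrix. Experiments have been read as suggesting linear growth in $N$ [22, §35]. The best published bound known to us is of order $N^{3/2}$. It is due to Banks, Kulkarni, Mukherjee and Srivastava [4], and it also covers deterministic shifts; see [14] for non-Gaussian entries. A Hilbert–Schmidt estimate based on the known results for pairs of eigenvectors stops at $N^{1+o(1)}$, since it cannot see cancellations among three or more of them.

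We show that the true order for complex Gaussian matrices is $N^{3/4}$, and we find the limiting distribution. The result holds for a product of any fixed number of independent factors.

The method comes from the exact solution of Gaussian product ensembles presented in Ipsen's thesis [17], following [1, 2]. There, a generalised Schur decomposition makes all factors triangular at once. The entries above the diagonals turn out to be independent Gaussians and are integrated out. We keep these entries, and we use the fact that they are independent for *every* ordering of the eigenvalues. Each term in a high moment of the eigenvector matrix can therefore be evaluated in an ordering adapted to that term.

### Outline

Section 1 states the result. Section 2 describes the eigenvectors conditionally on the eigenvalues. Section 3 contains the main step, a polylogarithmic bound on the norm of the eigenvector matrix. Section 4 finds the law of the largest eigenvalue condition number and completes the proof. Open problems are discussed in section 5, and estimates for the eigenvalue process are proved in an appendix.

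## 1 Why the eigenvector matrix?

**Definition 1.1.** Let $Y$ have simple eigenvalues $z_1,\dots,z_N$, with right and left eigenvectors $R_i$ and $L_i$ of unit length. The spectral projections, the eigenvalue condition numbers and the eigenvector condition number are
$$
P_i=\frac{R_iL_i^\dagger}{L_i^\dagger R_i},\qquad \kappa_i=\|P_i\|,\qquad \kappa_V(Y)=\inf\{\|V\|\,\|V^{-1}\|: V^{-1}YV\text{ is diagonal}\},
$$
where $\|\cdot\|$ is the operator norm.

The number $\kappa_V$ is the constant in the Bauer–Fike theorem and in the bound $\|f(Y)\|\le\kappa_V\max_i|f(z_i)|$. It also enters the analysis of algorithms for diagonalisation [3]. For the ordinary condition number of a Gaussian matrix, the limit law is Edelman's [13]. *What is the corresponding law for the eigenvector problem?*

Throughout, $n\ge1$ is fixed and $Y=X_n\cdots X_1$. The $X_\ell$ are independent $N\times N$ matrices whose entries are independent standard complex Gaussians.

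**Proposition 1.2 (Main result).** *For every $y>0$,*
$$
\lim_{N\to\infty}\mathbb P\big[\kappa_V(Y)\le y\sqrt n\,N^{3/4}\big]=\exp\Big[-\frac{4}{3y^4}\Big],
$$
*and $\kappa_V(Y)/\max_i\kappa_i\to2$ in probability. Moreover, there is a constant $C=C(n)$ such that $V_1=(R_1,\dots,R_N)$ satisfies*
$$
\|V_1\|\le(\log N)^C,\qquad \|V_1\|\,\|V_1^{-1}\|\le N^{3/4}(\log N)^C
$$
*with probability tending to one.*

Thus the exponent is $3/4$ whether the eigenvectors are scaled optimally or to unit length.

## 2 From eigenvalues to eigenvectors

We use a geometry in which the eigenvalues have asymptotically constant density. For $z\neq0$, write $r=|z|^{1/n}$ and let $w$ be an $n$-th root of $z$. Put
$$
d(z,z')=\sqrt n\,\min_{\omega^n=1}|w-\omega w'|,\qquad dA=n\,d^2w .
$$
This turns the $z$-plane into a flat cone with area element $dA$. In the product $|z-z'|=\prod_\omega|w-\omega w'|$, all factors except the smallest are comparable to $r+r'$. Hence, for $g\ge0$,
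$$
|z-z'|\ge C^{-1}d(z,z')(r+r')^{n-1},\qquad \int g(d(z,z'))\,dA(z')\le2\pi\int_0^\infty g(t)\,t\,dt. \tag{2.1}
$$

Let $\mathcal E$ be the event that $r_i\ge r_0$ for all eigenvalues. By lemma 2.4(a) below, $\mathbb P[\mathcal E^c]\to0$ as $r_0\to0$, uniformly in $N$. We therefore work on $\mathcal E$ and let $r_0\to0$ last. Constants may depend on $n$ and $r_0$, but exponents of $\log N$ depend on $n$ only. The symbol $\gamma_k$ denotes a gamma variable of shape $k$, and $e_k$ a standard exponential variable. These are independent whenever they appear together.

### 2.1 Generalised Schur decomposition

The following is the result of [1, 2], as derived in [17, section 4.1 and appendix A].

**Proposition 2.1.** *We may write $X_\ell=U_\ell(\Lambda_\ell+T_\ell)U_{\ell-1}^\dagger$, with $U_\ell$ unitary, $U_0=U_n$, $\Lambda_\ell=\operatorname{diag}(\lambda_{\ell,1},\dots,\lambda_{\ell,N})$ and $T_\ell$ strictly upper-triangular. The eigenvalues of $Y$ are $z_i=\lambda_{1,i}\cdots\lambda_{n,i}$. If they are listed in uniformly random order, then the matrices $\Lambda_\ell,T_\ell$ have joint density proportional to*
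$$
\prod_{i<j}|z_j-z_i|^2\prod_{\ell=1}^n e^{-\operatorname{Tr}\Lambda_\ell^\dagger\Lambda_\ell-\operatorname{Tr}T_\ell^\dagger T_\ell}.
$$

The first product is constant once the eigenvalues are given. Consequently, **we may condition on the eigenvalues and then list them in any order we like**. The entries of the $T_\ell$ remain independent standard Gaussians. Independently of these, and independently for each $i$, the vector $(\lambda_{1,i},\dots,\lambda_{n,i})$ consists of standard Gaussians conditioned to have product $z_i$.

**Lemma 2.2.** *Let $\sigma_i=\max_\ell|\lambda_{\ell,i}|-\min_\ell|\lambda_{\ell,i}|$. Then $\big||\lambda_{\ell,i}|-r_i\big|\le\sigma_i$ and $\mathbb E[e^{\sigma_i^2/2}\mid z_i]\le2^{n-1}$.*

*Proof.* The first claim holds because $r_i$ is the geometric mean of the moduli. Write $|\lambda_{\ell,i}|=r_ie^{t_\ell}$. On the hyperplane $\sum t_\ell=0$, the density of $t$ is proportional to $e^{-H}$, where $H=\sum_\ell|\lambda_{\ell,i}|^2-nr_i^2$.

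Replace the largest and the smallest modulus by their geometric mean and apply the arithmetic–geometric mean inequality. This gives $H\ge\sigma_i^2$. Also $H(t)/2\ge H(t/2)$, since $H$ is convex and $H(0)=0$. Hence $\int e^{-H/2}\le2^{n-1}\int e^{-H}$. ∎

As in [9], we linearise the product. Let $\mathbf X$ act on $n$-tuples of vectors, indexed by $\ell$ modulo $n$, through $(\mathbf Xv)^{(\ell)}=X_\ell v^{(\ell-1)}$. Choose a root $w_j$ of each $z_j$. It is a simple eigenvalue of $\mathbf X$, and the components $\ell=0$ of its right and left eigenvectors are eigenvectors of $Y$.

Pass to the Schur bases and group the coordinates by the matrix index $i$. Then $\mathbf X$ is block upper-triangular with $n\times n$ blocks. The diagonal block $\mathbf D_i$ and the block $\mathbf T_{ik}$, $i<k$, are weighted cyclic shifts, with entries $\lambda_{\ell,i}$ and $(T_\ell)_{ik}$ in position $(\ell,\ell-1)$. Since $\mathbf D_i^n=z_i$, it follows from (2.1) that on $\mathcal E$
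$$
(w_j-\mathbf D_i)^{-1}=\sum_{s=0}^{n-1}\frac{w_j^{n-1-s}\mathbf D_i^s}{z_j-z_i},\qquad
\|(w_j-\mathbf D_i)^{-1}\|\le\frac{C(1+\sigma_i)^{n-1}}{d(z_i,z_j)}. \tag{2.2}
$$

### 2.2 Growth of a left eigenvector

Let $f=(f(1),\dots,f(N))$ be the row eigenvector of $\mathbf X$ for $w_j$. It vanishes before position $j$, the block $f(j)$ is an eigenvector of $\mathbf D_j$, and
$$
f(k)=\Big(\sum_{i<k}f(i)\mathbf T_{ik}\Big)(w_j-\mathbf D_k)^{-1},\qquad k>j. \tag{2.3}
$$
Put $p_\ell(k)=\sum_{i\le k}|f(i)_\ell|^2$. We write $\mathbb E_{k-1}$ for the expectation given all eigenvalues and the leading $(k-1)\times(k-1)$ corners of the triangular factors.

**Lemma 2.3.** *Let $k>j$, $d=d(z_j,z_k)$ and $2\le q\le3$. On $\mathcal E$ there are numbers $a_s\ge0$, depending only on $z_j$ and $z_k$, such that*
$$
\mathbb E_{k-1}\,p_\ell(k)=p_\ell(k-1)+\sum_{s=0}^{n-1}a_s\,p_{\ell+s+1}(k-1), \tag{2.4}
$$
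$$
\mathbb E_{k-1}\sum_\ell p_\ell(k)^q\le\big(1+qc+Cd^{-4}+Cd^{-2q}\big)\sum_\ell p_\ell(k-1)^q. \tag{2.5}
$$
*Here $c=c(z_j,z_k):=\sum_sa_s$ satisfies*
$$
c\le Cd^{-2},\qquad c=\frac1n\sum_{\omega^n=1}\frac1{|w_j-\omega w_k|^2}+O(d^{-3}). \tag{2.6}
$$

*Proof.* The components of the bracket in (2.3) are conditionally independent Gaussians, and the $\ell$-th has variance $p_{\ell+1}(k-1)$. The $\lambda_{\ell,k}$ are exchangeable in $\ell$, so (2.2) gives (2.4) with
$$
a_s=\frac{r_j^{2(n-1-s)}\,\mathbb E\big[|\lambda_{1,k}\cdots\lambda_{s,k}|^2\mid z_k\big]}{|z_j-z_k|^2}.
$$
For $s\ge1$ the expectation is $r_k^{2s}+O(r_k^{2s-1})$, by lemma 2.2. The main terms add up to the sum in (2.6), by Parseval's identity for the cyclic group. The error is at most $Cd^{-2}/(r_j+r_k)\le Cd^{-3}$.

Similarly, $\mathbb E_{k-1}|f(k)_\ell|^{2\alpha}\le Cd^{-2\alpha}\max_{\ell'} p_{\ell'}(k-1)^\alpha$ for $1\le\alpha\le3$. Now (2.5) follows from
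$$
(p+t)^q\le p^q+qp^{q-1}t+C(p^{q-2}t^2+t^q)
$$
and Hölder's inequality $\sum_\ell p_\ell^{q-1}p_{\ell+s+1}\le\sum_\ell p_\ell^q$. ∎

For $n=1$ the recursion is scalar. It gives the known identity [8, 11]
$$
\kappa_1^2\overset d=\prod_{k>1}\Big(1+\frac{e_k}{|z_1-z_k|^2}\Big), \tag{2.7}
$$
valid for any triangular matrix with prescribed distinct diagonal entries and independent standard Gaussians above the diagonal.

### 2.3 Correlations of the eigenvalues

By proposition 2.1, the eigenvalues form a determinantal process with a projection kernel. Let $\rho$ be its density with respect to $dA$.

If we condition on the points of a finite set $Z$ being eigenvalues, then the remaining eigenvalues again form such a process [21]. Its density satisfies $\rho^Z\le\rho$ and $\int(\rho-\rho^Z)\,dA=|Z|$. Correlation functions are products of successive conditional densities. For $g\ge0$, the conditioned process obeys the standard inequalities
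$$
\mathbb E\prod_k(1+g(z_k))\le\exp\int g\rho^Z\,dA,\qquad \operatorname{var}\sum_kg(z_k)\le\int g^2\rho^Z\,dA. \tag{2.8}
$$
The next lemma is proved in the appendix.

**Lemma 2.4.**

*(a) The density $\rho$ is bounded by a locally integrable function independent of $N$, and $\rho\le\pi^{-1}(1+C/r)$ for $r\ge r_0$. For fixed $\eta>0$, we have $\rho=\pi^{-1}(1+O(1/r))$ when $r_0^2\le r^2\le(1-\eta)N$, and $\int_{r^2>(1+\eta)N}\rho\,dA\to0$.*

*(b) For $r\ge r_0$ and $|Z|$ bounded, $\rho^Z(z)\le C\prod_{z'\in Z}\min\{1,d(z,z')^2\}$.*

*(c) Fix distinct $\zeta_1,\dots,\zeta_m$ with $0<|\zeta_a|<1$, and put $\hat z_a=N^{n/2}\zeta_a$. Near $\hat z_a$, use the isometric coordinate $u$ defined by $z=\hat z_a(1+u/(\sqrt n\,\hat r_a))^n$. Let $Z$ consist of $\nu$ points near each $\hat z_a$: the point $u=0$ if $\nu=1$, and the points $u=0$ and $u=\epsilon_a\to0$ if $\nu=2$.*

*For $\nu=2$, the correlation function at $Z$ is $(1+o(1))\prod_a|\epsilon_a|^2/\pi^2$. In both cases, conditionally on $Z$, the remaining eigenvalues near the $\hat z_a$ converge to $m$ independent point processes. Each has squared moduli distributed as $\{\gamma_{\nu+1},\gamma_{\nu+2},\dots\}$.*

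We record two consequences of (a) and (2.6). The sum over $\omega$ unfolds the cone to the $w$-plane, where
$$
\frac1\pi\int_{|w'|^2\le N,\ |w'-w|\ge t}\frac{d^2w'}{|w-w'|^2}=\log\frac{N-|w|^2}{t^2}
$$
for $|w|+t<\sqrt N$. Below, the integrals are restricted to $r'\ge r_0$. Uniformly in $r\ge r_0$, we obtain
$$
\int_{d(z,z')\ge1}c(z,z')\rho(z')\,dA\le\log N+C. \tag{2.9}
$$
If $r^2/N$ converges to a point of $(0,1)$ and $R\ge1$ is fixed, then
$$
\int_{d(z,z')\ge R}c(z,z')\rho(z')\,dA=\log\frac{n(N-r^2)}{R^2}+O(R^{-1})+o(1). \tag{2.10}
$$

## 3 Norm of the eigenvector matrix

Two eigenvectors have an inner product of order $1/d(z_i,z_j)$. A cyclic product of $q$ inner products therefore carries only $q$ such factors in absolute value. We will see that its expectation carries $2(q-1)$ of them, arranged along a spanning tree.

Let $\Pi_i$ be the orthogonal projection onto the right eigenvector of $\mathbf X$ for $w_i$. Set
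$$
p=\lceil\log N\rceil,\qquad B=(\log N)^2,\qquad M=B^{n+1},\qquad h(t)=\min\{1,(pM/t)^2\}.
$$

**Lemma 3.1.** *Let $N$ be large, and condition on eigenvalues for which $\mathcal E$ holds. For any indices $i_1,\dots,i_p$, with $S=\{i_1,\dots,i_p\}$,*
$$
\big|\mathbb E\operatorname{Tr}\Pi_{i_1}\cdots\Pi_{i_p}\big|\le N^{-p}+2^{p+1}p^p\sum_{\mathcal T}\prod_{\{i,j\}\in\mathcal T}h(d(z_i,z_j)),
$$
*where $\mathcal T$ runs over the spanning trees of $S$.*

*Proof.* *(i) Choice of ordering.* For $i,j\in S$, let $b(i,j)$ be the minimum, over paths in $S$ from $i$ to $j$, of the $d$-length of the longest step. Clearly $b(i,j)\le d(z_i,z_j)$.

The relations $b\le t$ are nested equivalence relations on $S$, so $S$ can be ordered in such a way that all their classes are intervals. Place $S$ in the first $q=|S|$ positions of the Schur form, in this order. Then
$$
b(i,k)\le b(i,j)\qquad\text{for } i<k\le j\le q. \tag{3.1}
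$$
Call an edge $e=\{i,j\}$ *long* if $b(e)\ge pM$, and *short* otherwise. The short edges divide $S$ into classes, which are intervals.

The trace depends only on the leading $q\times q$ blocks of $\mathbf X$. Let $\mathcal A$ be the event that $\sigma_i\le B$ and $\|\mathbf T_{ij}\|\le B$ for all these blocks. By lemma 2.2, $\mathbb P[\mathcal A^c]\le Cp^2e^{-B^2/2}\le N^{-p}$. The trace has modulus at most one, so it suffices to work on $\mathcal A$.

*(ii) Analytic continuation.* Multiply $\mathbf T_e$ by a complex parameter $s_e$ for each long edge, and set $s_e=1$ for short edges. Let $s$ range over the polydisc $|s_e|\le b(e)/M$, all of whose radii are at least $p$.

The right eigenvector $v_j(s)$ for $w_j$ is a polynomial in $s$. Its block $v(j)$ is a fixed eigenvector of $\mathbf D_j$, its later blocks vanish, and
$$
v(i)=(w_j-\mathbf D_i)^{-1}\sum_{i<k\le j}s_{ik}\mathbf T_{ik}v(k),\qquad i<j .
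$$
The blocks in the class of $j$ do not depend on $s$, and together they form $v_j(0)$.

If $i$ precedes this class, then $b(i,j)\ge pM$. By (3.1), $|s_{ik}|\le d(z_i,z_j)/M$ in every term of the sum. Hence (2.2) gives
$$
|v(i)|\le \frac{CB^n}M\sum_k|v(k)|\le\frac{C\sqrt q}{B}\,|v_j(s)| .
$$
Since $q/B\to0$, we have $|v_j(s)-v_j(0)|\le|v_j(0)|/10$ throughout the polydisc. Therefore
$$
\Pi_j(s)=\frac{v_j(s)\,v_j(\bar s)^\dagger}{v_j(\bar s)^\dagger v_j(s)}
$$
is holomorphic, has rank one and has norm at most $2$. At $s=(1,\dots,1)$ it equals $\Pi_j$. By Cauchy's estimate,
$$
\operatorname{Tr}\Pi_{i_1}(s)\cdots\Pi_{i_p}(s)=\sum_\alpha F_\alpha s^\alpha,\qquad |F_\alpha|\le2^p\prod_{e\text{ long}}\Big(\frac M{b(e)}\Big)^{\alpha_e}.
$$

*(iii) Cancellations.* Suppose that the support of $\alpha$, together with the short edges, does not connect $S$. Set the parameters of all other long edges to zero. The matrix becomes a direct sum, and two consecutive projections in the trace belong to different summands. The trace then vanishes identically, so $F_\alpha=0$.

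Next, the map $\mathbf T_e\mapsto-\mathbf T_e$ preserves both the conditional law and $\mathcal A$, and it multiplies $F_\alpha$ by $(-1)^{\alpha_e}$. Thus $\mathbb E[F_\alpha1_{\mathcal A}]=0$ unless every $\alpha_e$ is even.

Each surviving $\alpha$ therefore has $\alpha_e\ge2$ on all long edges of some spanning tree. Summing the geometric series gives
$$
\big|\mathbb E[1_{\mathcal A}\operatorname{Tr}\Pi_{i_1}\cdots\Pi_{i_p}]\big|\le2^p(1-p^{-2})^{-p^2/2}\sum_{\mathcal T}\prod_{e\in\mathcal T}h(b(e)).
$$
The middle factor is at most $2$, and there are at most $p^p$ trees.

It remains to replace $b$ by $d$. If the relation $b\le t$ has $k$ classes, then every spanning tree has at least $k-1$ edges with $b>t$. A minimal spanning tree for $d$ has exactly $k-1$ edges with $d>t$. Since $h$ is non-increasing, each product above is at most $\prod h(d(e))$ taken over this minimal tree. ∎

**Proposition 3.2.** *There is $C_0=C_0(n)$ such that, with probability tending to one,*
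$$
\Big\|\sum_iR_iR_i^\dagger\Big\|\le(\log N)^{C_0}\qquad\text{and}\qquad\Big\|\sum_iL_iL_i^\dagger\Big\|\le(\log N)^{C_0}.
$$

*Proof.* By (2.8) and lemma 2.4(a), a given unit ball contains more than $3\log N$ eigenvalues with probability $O(N^{-3})$. With probability tending to one, all eigenvalues lie in the region $r^2\le2N$, which is covered by $O(N)$ unit balls. So, with probability tending to one,
$$
H:=\max_i\sum_jh(d(z_i,z_j))\le C(pM)^2(\log N)^2 .
$$

Condition on such eigenvalues, with $\mathcal E$ holding, and sum lemma 3.1 over all words $i_1,\dots,i_p$. A set $S$ arises from at most $p^p$ words. For a fixed tree on $q$ labelled vertices, summing over the positions of the vertices, leaf by leaf, gives at most $NH^{q-1}$. Therefore
$$
\mathbb E\operatorname{Tr}\Big(\sum_i\Pi_i\Big)^p\le1+2^{p+1}p^{3p+1}NH^{p-1}\le N(\log N)^{C_1p}.
$$
By Markov's inequality, $\|\sum_i\Pi_i\|\le(\log N)^{C_1+1}$, except with probability at most $N(\log N)^{-p}\to0$.

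To return to $Y$, place $z_i$ first in the Schur form. Its eigenvector satisfies $|v^{(\ell)}|=|\lambda_{\ell,1}|\,|v^{(\ell-1)}|/r_i$. By lemma 2.2 and a union bound, with probability tending to one we have $|v^{(0)}|\ge(\log N)^{-n}|v|$ for every $i$. Then $\sum_iR_iR_i^\dagger$ is at most $(\log N)^{2n}$ times the compression of $\sum_i\Pi_i$ to the component $\ell=0$.

The bound for left eigenvectors follows because $Y^\dagger$ has the same law as $Y$. ∎

**Remark 3.3.** Bounding connected terms by spanning trees is familiar from cluster expansions. Here it relies on the sign symmetry of each $\mathbf T_e$ separately. For $n\ge2$, this symmetry is visible in the triangular factors rather than in their product, which is why the generalised decomposition is needed.

## 4 Asymptotic results for large matrix dimension

### 4.1 Tail estimates

Let $\delta_i$ be the $d$-distance from $z_i$ to the nearest other eigenvalue.

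**Lemma 4.1.** *For $x\ge N$, $0<a\le1$ and every Borel set $\Omega$,*
$$
\mathbb E\big[1_{\mathcal E}\,\#\{i:z_i\in\Omega,\ \kappa_i^2>x\}\big]\le C\Big(\frac Nx\Big)^2\int_\Omega\rho\,dA, \tag{4.1}
$$
$$
\mathbb E\big[1_{\mathcal E}\,\#\{i:\delta_i>a,\ \kappa_i^2>x\}\big]\le\frac{CN}a\Big(\frac Nx\Big)^{5/2}. \tag{4.2}
$$

*Proof.* Place the eigenvalue in question first, so that $\kappa_1^2=p_0(N)/p_0(1)$. The ratios $p_\ell(1)/p_0(1)$ are at most $(1+\sigma_1/r_0)^{2n}$. By lemma 2.2 and (2.5) with $q=5/2$,
$$
\mathbb E[\kappa_1^5\mid z_1,\dots,z_N]\le C\prod_{k>1}(1+g(z_k)),\qquad g=\tfrac52c+Cd^{-4}+Cd^{-5},
$$
where $c$ and $d$ are measured from $z_1$.

Suppose that the nearest neighbour $z_2$ lies at distance $t\le1$, and condition on $Z=\{z_1,z_2\}$. Only points with $d\ge t$ occur in the remaining product. For $t\le d\le1$, lemma 2.4(b) gives $\rho^Z\le Cd^4$, so this region contributes $O(1)$ to $\int g\rho^Z\,dA$. By (2.9), the region $d\ge1$ contributes at most $\frac52\log N+C$.

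Hence (2.8) and Markov's inequality bound the conditional probability of $\mathcal E\cap\{\delta_1=t,\ \kappa_1^2>x\}$ by $C\min\{1,(N/xt^2)^{5/2}\}$. Given $z_1$, the density of $z_2$ is at most $Ct^2$. The case $\delta_1>1$ is treated in the same way with $Z=\{z_1\}$. Altogether,
$$
\mathbb P[\mathcal E,\ \delta_1>a,\ \kappa_1^2>x\mid z_1]\le C\Big(\frac Nx\Big)^{5/2}+C\int_a^1\min\Big\{1,\Big(\frac N{xt^2}\Big)^{5/2}\Big\}t^3\,dt .
$$
This is at most $C(N/x)^{5/2}/a$, and it is at most $C(N/x)^2$ even for $a=0$. Integration over $z_1$ gives both claims. ∎

### 4.2 Microscopic limits

**Proposition 4.2.** *In the setting of lemma 2.4(c), condition on $Z$. Let $\hat\kappa_a$ be the condition number of the eigenvalue $\hat z_a$, and put $N_a=n(N-\hat r_a^2)$.*

- *For $\nu=1$, the variables $\hat\kappa_a^2/N_a$ converge jointly in law to independent copies of $1/\gamma_2$.*
- *For $\nu=2$, the variables $|\epsilon_a|^2\hat\kappa_a^2/N_a$ converge jointly in law to independent copies of $Q=\gamma_1/\gamma_3$. The ratio of the two condition numbers in each pair tends to one in probability.*

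*Proof.* Fix $R\ge1$, and let the $a$-th cluster consist of the eigenvalues within distance $R$ of $\hat z_a$. The cluster sizes are tight. List the clusters first, one after another, each beginning with its points of $Z$. We take limits in the order $N\to\infty$, $R\to\infty$, $r_0\to0$. The event $\mathcal E$ may be assumed under the conditioning, because $\rho^Z\le\rho$.

*(i) Inside a cluster.* Given the eigenvalues, the diagonal blocks belonging to different clusters are independent. In the $a$-th cluster, lemma 2.2 gives $|\lambda_{\ell,k}|=\hat r_a+O(1)$ in probability.

Expand the product of the triangular blocks in powers of the $T_\ell$. Given the diagonals, the linear terms have independent Gaussian entries of variance $n\hat r_a^{2n-2}(1+o(1))$. The higher terms are $O(\hat r_a^{n-2})$. Subtract $\hat z_a$ from the block of $Y$ and multiply by $\hat r_a/(\sqrt n\,\hat z_a)$. The resulting triangular matrix $A$ has diagonal entries $u_k(1+o(1))$. Its upper entries are independent standard Gaussians up to errors $o(1)$.

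Let $\kappa^{\mathrm{cl}}$ denote condition numbers computed within this block. For $\nu=1$, equation (2.7) shows that $(\kappa_1^{\mathrm{cl}})^2$ converges in law to
$$
G_R=\prod_{|u_k|<R}\big(1+e_k/|u_k|^2\big),
$$
where the product is over the limiting process in lemma 2.4(c).

For $\nu=2$, the spectral projections of $A$ satisfy
$$
(A_{11}-A_{22})P_1=(A-A_{22})(P_1+P_2),
$$
and the same identity holds with $1$ and $2$ exchanged. The sum $P_1+P_2$ remains continuous in $A$ as the two eigenvalues merge. Hence $|\epsilon_a|\kappa_1^{\mathrm{cl}}$ and $|\epsilon_a|\kappa_2^{\mathrm{cl}}$ differ by $o(1)$. By (2.7), their squares converge in law to $\gamma_1G_R$. The limits for different clusters are independent.

We may take $|u_k|^2=\gamma_k$ for $k>\nu$. The variables $\gamma_k/(\gamma_k+e_k)$ are independent with laws $\mathrm{Beta}(k,1)$, so their product over $\nu<k\le K$ has law $\mathrm{Beta}(\nu+1,K-\nu)$. In probability, the cut-offs $\gamma_k<R^2$ and $k\le R^2$ differ in $O(R)$ factors, each of the form $1+O(e_kR^{-2})$. Therefore
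$$
G_R/R^2\to1/\gamma_{\nu+1}\quad\text{in law as }R\to\infty. \tag{4.3}
$$

*(ii) Outside the cluster.* Let $z_j\in Z$ belong to the $a$-th cluster. The restrictions of its eigenvectors to the cluster are eigenvectors of the block. The pairing of the left and the right eigenvector involves position $j$ only. So $\kappa_j^2/(\kappa_j^{\mathrm{cl}})^2$ is the product of the factors by which the two squared norms grow outside the cluster.

On the cluster, $(\Lambda_\ell+T_\ell)/w_j$ is unitary up to $o(1)$. Thus the $n$ components of either restricted eigenvector of $\mathbf X$ have asymptotically equal norms. The right eigenvector extends only to earlier clusters, which lie at distance of order $\sqrt N$. By (2.2), its norm grows by a factor $1+o(1)$.

For the left eigenvector, put $J=\prod_k(1+c(z_j,z_k))$, where $k$ runs over the positions after the cluster. Normalise so that all $p_\ell$ equal $1+o(1)$ at the end of the cluster. Given the eigenvalues and the cluster block, (2.4) and (2.5) yield
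$$
\mathbb E\,p_\ell(N)=(1+o(1))J,\qquad \mathbb E\sum_\ell p_\ell(N)^2\le(1+o(1))\,nJ^2\exp\Big[C\sum_kd(z_j,z_k)^{-4}\Big].
$$
The last sum has mean $O(R^{-2})$. Chebyshev's inequality shows that $p_0(N)/J\to1$ in probability in the iterated limit.

Finally, consider $\log J$. The earlier clusters would contribute $o(1)$ to it, so we may include them. By (2.8), the resulting sum has variance $O(R^{-2})$. Replacing $\rho^Z$ by $\rho$ changes its mean by $O(R^{-2})$. By (2.10), this mean is $\log(N_a/R^2)+O(R^{-1})+o(1)$. Hence $JR^2/N_a\to1$ in probability, and the proposition follows from (4.3). ∎

**Remark 4.3.** The case $\nu=1$ extends the inverse gamma law of [8, 16] from one matrix to products. Since $\mathbb E[1/\gamma_2]=1$, the scale $n(N-r^2)$ agrees with the mean predicted in [5, 10].

### 4.3 The largest eigenvalue condition number

We count close pairs by factorial moments, as is done for smallest gaps in [6, 20].

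**Proposition 4.4.** *For $x>0$,*
$$
\lim_{N\to\infty}\mathbb P\big[\max_i\kappa_i^2\le x\,nN^{3/2}\big]=\exp\Big[-\frac1{12x^2}\Big].
$$

*Proof.* Fix $0<\eta<1/2$ and $K>1$. Let $\mathcal N$ count the pairs $(i,j)$ with $r_i<r_j$ such that

- $\eta\le r_i^2/N\le1-\eta$ and $d(z_i,z_j)\le KN^{-1/4}$;
- no third eigenvalue lies within distance $N^{-1/8}$ of $z_i$;
- $\max\{\kappa_i^2,\kappa_j^2\}>x\,nN^{3/2}$.

For large $N$, distinct pairs of this kind are disjoint. The $m$-th factorial moment of $\mathcal N$ is thus an integral of the $2m$-point correlation function, multiplied by the conditional probability of the last two requirements.

Describe each pair by $s=r_i^2/N$, by $t=\sqrt N|\epsilon|^2$ and by two angles. After integration over the angles, the measure $\pi^{-2}|\epsilon|^2\,dA\,d^2\epsilon$ on pairs with $r_i<r_j$ becomes $\frac12t\,ds\,dt$ in the limit.

Lemma 2.4(b) bounds the correlation function by $C\prod_a|\epsilon_a|^2$, so dominated convergence applies. It also shows that the second requirement has conditional probability tending to one. By lemma 2.4(c) and proposition 4.2, the factorial moments converge to $\theta^m$, where
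$$
\theta=\int_\eta^{1-\eta}ds\int_0^{K^2}\frac{t\,dt}2\;\mathbb P[(1-s)Q>xt].
$$
Hence $\mathcal N$ is asymptotically Poisson with mean $\theta$. We have $\mathbb EQ^2=\mathbb E\gamma_1^2\,\mathbb E\gamma_3^{-2}=1$, so as $\eta\to0$ and $K\to\infty$,
$$
\theta\to\frac{\mathbb EQ^2}{4x^2}\int_0^1(1-s)^2\,ds=\frac1{12x^2}.
$$

It remains to bound the probability that $\mathcal N=0$ although some $\kappa_i^2$ exceeds $x\,nN^{3/2}$. On $\mathcal E$, eigenvalues with $r_i^2/N\notin[2\eta,1-2\eta]$ contribute $O(\eta)+o(1)$, by (4.1). Those with $\delta_i>KN^{-1/4}$ contribute $O(1/K)$, by (4.2). Close pairs violating the second requirement contribute $o(1)$, by lemma 2.4(b). Let $N\to\infty$, then $\eta\to0$ and $K\to\infty$, and finally $r_0\to0$. ∎

### 4.4 The eigenvector condition number

*Proof of proposition 1.2.* Any diagonalising matrix conjugates $1-2P_i$ to a diagonal matrix of signs. Hence
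$$
\kappa_V\ge2\max_i\kappa_i-1 .
$$
For the upper bound, take $V$ with columns $\sqrt{\kappa_i}\,R_i$. Up to phases, $V^{-1}$ has rows $\sqrt{\kappa_i}\,L_i^\dagger$, so
$$
\kappa_V^2\le\Big\|\sum_i\kappa_iR_iR_i^\dagger\Big\|\,\Big\|\sum_i\kappa_iL_iL_i^\dagger\Big\|. \tag{4.4}
$$

Let $\Theta=(\log N)^{C_0+1}$ and $I=\{i:\kappa_i>N^{3/4}/\Theta\}$. By proposition 3.2, the indices outside $I$ contribute at most $N^{3/4}/\log N$ to either norm. On $\mathcal E$, each of the following statements fails with probability $o(1)$.

1. We have $|I|\le\Theta^5$. This follows from (4.1).
2. Every $i\in I$ belongs to a pair of eigenvalues at distance at most $a=N^{-1/5}$. This follows from (4.2).
3. No two different such pairs lie within distance $N^{1/10}$ of each other. By lemma 2.4(b), the expected number of violations, overlapping pairs included, is $O(N\cdot N^{1/5}a^8)=o(1)$.
4. For all $i\ne j$, we have $|R_i^\dagger R_j|\le(\log N)^{n+1}/d(z_i,z_j)$. To see this, place $z_i$ and $z_j$ first. The inner product is at most the modulus of the $(1,2)$ entry of the triangular form of $Y$, divided by $|z_i-z_j|$. Now apply lemma 2.2, (2.1) and a union bound.

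By 2 and 3, each eigenvalue indexed by $I$ has at most one other such eigenvalue within distance $N^{1/10}$. By 1 and 4, the Gram matrix of $(R_i)_{i\in I}$ therefore has absolute row sums at most $2+o(1)$. Consequently,
$$
\Big\|\sum_i\kappa_iR_iR_i^\dagger\Big\|\le(2+o(1))\max_i\kappa_i+\frac{N^{3/4}}{\log N}.
$$
The same holds for the $L_i$, by passing to $Y^\dagger$.

Together with (4.4) and proposition 4.4, this proves that $\kappa_V/\max_i\kappa_i\to2$ in probability. The limit law follows by taking $x=y^2/4$.

Finally, $\|V_1\|^2=\|\sum_iR_iR_i^\dagger\|$ and $\|V_1^{-1}\|^2\le\max_i\kappa_i^2\,\|\sum_iL_iL_i^\dagger\|$. Propositions 3.2 and 4.4 give the remaining claims. ∎

## 5 Summary, discussion and open problems

The eigenvector condition number of a product of complex Gaussian matrices grows like $N^{3/4}$ and has a Fréchet limit. The number of factors enters only through the scale $\sqrt n$. To leading order, the whole basis is as badly conditioned as its worst pair of nearly colliding eigenvalues. The remaining eigenvectors do not add up coherently, because their joint moments decay along trees.

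Several questions are left open.

- Our exponent of $\log N$ in the bound for $\|V_1\|$ is not optimised. The second moment of the Gram matrix suggests the order $\sqrt{\log N}$. If this is correct, it would help to explain why the growth looks nearly linear at moderate $N$.
- For real matrices, the Schur form has the sign symmetry used in section 3. The estimates of section 4 would, however, need separate treatment near the real axis.
- We have not treated a number of factors growing with $N$.
- For deterministic shifts, as in [4], and for non-Gaussian entries, the entries of the Schur form are no longer independent. Our results make no claim in these cases.

## Appendix A: Estimates for the eigenvalue process

This appendix proves lemma 2.4. For the bulk limit at a single point, see also [2, 19].

The correlation kernel is the inner product of the vectors $\psi(z)=(z^k/(k!)^{n/2})_{0\le k<N}$. The reference measure is the law of a product of $n$ standard complex Gaussians, whose density is a Meijer $G$-function [17]. By the known asymptotics of this function [15], the density with respect to $dA$ is
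$$
\mu(z)=\pi^{-1}\sqrt n\,(2\pi r^2)^{(n-1)/2}e^{-nr^2}\big(1+O(r^{-2})\big),\qquad r\to\infty.
$$
It is positive and continuous for $z\ne0$.

*(a)* We have $\rho=\mu\sum_{k<N}r^{2nk}/(k!)^n$. The series over all $k\ge0$ is a locally integrable majorant. Its terms are proportional to $n$-th powers of Poisson probabilities of mean $r^2$.

By Stirling's formula, this majorant equals $\pi^{-1}(1+O(1/r))$. Under the normalised weights, $\xi=\sqrt n(k-r^2)/r$ is asymptotically standard normal, with bounded exponential moments. The terms with $k\ge N$ are exponentially small when $r^2\le(1-\eta)N$.

Under the $k$-th term, viewed as a probability density in $z$, the variable $r^{2n}$ is a product of $n$ independent copies of $\gamma_{k+1}$. So the mass of the region $r^2>(1+\eta)N$ is at most $nN\,\mathbb P[\gamma_N>(1+\eta)N]\to0$.

*(b)* The conditioned kernel reproduces the polynomials of degree less than $N$ that vanish on $Z$. Thus $\rho^Z(z)$ is the supremum of $|\phi(z)|^2\mu(z)$ over such polynomials of unit norm.

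On a disc of small fixed $d$-radius about $z$, the weight $\mu$ is within constant factors of $|\chi|^2$, for a holomorphic function $\chi$ without zeros. The mean value inequality bounds $\phi\chi$ by a constant on the disc of half that radius. Schwarz's lemma then supplies a factor $Cd(z,z')$ for each zero $z'\in Z$ in the smaller disc.

*(c)* In the coordinate $u$ near $\hat z_a$, divide $\psi(z)$ by the holomorphic factor
$$
|\psi(\hat z_a)|\,\big(1+u/(\sqrt n\,\hat r_a)\big)^{n\hat r_a^2}\,e^{u^2/2}.
$$
The $k$-th component of the result is that of $\psi(\hat z_a)/|\psi(\hat z_a)|$, multiplied by $\exp[\xi u(1+o(1))-u^2/2]$. By the normal approximation in (a), the kernel near $\hat z_a$ converges locally uniformly to $e^{u\bar u'}$. Since $\rho\to1/\pi$, the correspondingly modified weight converges to $e^{-|u|^2}/\pi$.

The kernel between different base points tends to zero. If $|\zeta_a|\ne|\zeta_b|$, the two vectors concentrate on disjoint ranges of $k$. Otherwise, the sum contains a factor $e^{ik\vartheta}$ with fixed $\vartheta\notin2\pi\mathbb Z$, against a slowly varying Gaussian profile.

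Conditioning on $Z$ projects out the vectors attached to its points. For $\nu=2$, replace the second vector of each pair by the difference quotient of the two. By Cauchy's formula, all inner products still converge. This gives the asserted correlation function, and the conditioned kernel converges to
$$
\delta_{ab}\sum_{k\ge\nu}\frac{(u\bar u')^k}{k!}.
$$
The limiting processes are therefore independent. By Kostlan's argument [18], the squared moduli of each are distributed as $\{\gamma_{k+1}:k\ge\nu\}$. ∎

## Bibliography

[1] K. Adhikari, N. K. Reddy, T. R. Reddy and K. Saha, *Determinantal point processes in the plane from products of random matrices*, Ann. Inst. Henri Poincaré Probab. Stat. **52** (2016), 16.

[2] G. Akemann and Z. Burda, *Universal microscopic correlation functions for products of independent Ginibre matrices*, J. Phys. A **45** (2012), 465201.

[3] J. Banks, J. Garza-Vargas, A. Kulkarni and N. Srivastava, *Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time*, Found. Comput. Math. **23** (2023), 1959.

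[4] J. Banks, A. Kulkarni, S. Mukherjee and N. Srivastava, *Gaussian regularization of the pseudospectrum and Davies' conjecture*, Comm. Pure Appl. Math. **74** (2021), 2114.

[5] S. Belinschi, M. A. Nowak, R. Speicher and W. Tarnowski, *Squared eigenvalue condition numbers and eigenvector correlations from the single ring theorem*, J. Phys. A **50** (2017), 105204.

[6] G. Ben Arous and P. Bourgade, *Extreme gaps between eigenvalues of random matrices*, Ann. Probab. **41** (2013), 2648.

[7] F. Benaych-Georges and O. Zeitouni, *Eigenvectors of non normal random matrices*, Electron. Commun. Probab. **23** (2018).

[8] P. Bourgade and G. Dubach, *The distribution of overlaps between eigenvectors of Ginibre matrices*, Probab. Theory Related Fields **177** (2020), 397.

[9] Z. Burda, R. A. Janik and B. Waclaw, *Spectrum of the product of independent random Gaussian matrices*, Phys. Rev. E **81** (2010), 041132.

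[10] Z. Burda, B. J. Spisak and P. Vivo, *Eigenvector statistics of the product of Ginibre matrices*, Phys. Rev. E **95** (2017), 022134.

[11] J. T. Chalker and B. Mehlig, *Eigenvector statistics in non-Hermitian random matrix ensembles*, Phys. Rev. Lett. **81** (1998), 3367.

[12] G. Cipolloni, L. Erdős and Y. Xu, *Optimal decay of eigenvector overlap for non-Hermitian random matrices*, preprint (2024).

[13] A. Edelman, *Eigenvalues and condition numbers of random matrices*, SIAM J. Matrix Anal. Appl. **9** (1988), 543.

[14] L. Erdős and H. C. Ji, *Wegner estimate and upper bound on the eigenvalue condition number of non-Hermitian random matrices*, Comm. Pure Appl. Math. **77** (2024).

[15] J. L. Fields, *The asymptotic expansion of the Meijer G-function*, Math. Comp. **26** (1972), 757.

[16] Y. V. Fyodorov, *On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry*, Comm. Math. Phys. **363** (2018), 579.

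[17] J. R. Ipsen, *Products of independent Gaussian random matrices*, doctoral dissertation, Bielefeld University (2015), arXiv:1510.06128.

[18] E. Kostlan, *On the spectra of Gaussian matrices*, Linear Algebra Appl. **162** (1992), 385.

[19] D.-Z. Liu and Y. Wang, *Universality for products of random matrices I: Ginibre and truncated unitary cases*, arXiv:1411.2787.

[20] D. Shi and Y. Jiang, *Smallest gaps between eigenvalues of random matrices with complex Ginibre, Wishart and universal unitary ensembles*, preprint (2012).

[21] T. Shirai and Y. Takahashi, *Random point fields associated with certain Fredholm determinants I*, J. Funct. Anal. **205** (2003), 414.

[22] L. N. Trefethen and M. Embree, *Spectra and pseudospectra*, Princeton University Press, 2005.
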